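\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Rd}{\R^4_\uparrow}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Corr}{Corr}

\title{The dynamical directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that exponential last passage percolation under Ornstein--Uhlenbeck dynamics converges, on the time scale $n^{-1/3}$, to a reversible and mixing Markov process of directed landscapes. The limit is characterized by the overlaps of geodesics. We also find the sharp threshold for noise sensitivity: resampling each weight with probability $p_n$ decorrelates the last passage values if and only if $p_nn^{1/3}\to\infty$.
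\end{abstract}

\section{Introduction}

The directed landscape is the scaling limit of last passage percolation. \citet{DOV} built it from the Airy line ensemble. \citet{DNV} proved that the classical integrable models converge uniformly to that ensemble, and \citet{DV} deduced that these models converge to the landscape.

These theorems describe one frozen environment. A basic question about ground states in a disordered medium is how they respond when the disorder changes. For last passage percolation in a box of size $n$, perturbations of strength $n^{-1/3}$ are predicted to be critical. \citet{GH} confirmed this exponent for the overlap of geodesics in the Brownian model, up to factors $n^{o(1)}$. Two questions remain. Do the last passage values themselves decorrelate beyond this scale? Is there a scaling limit at this scale?

For critical planar percolation, the analogous questions were answered by \citet{GPS1,GPS2}. In this paper we answer both for exponential last passage percolation. In particular, we construct a canonical dynamics on the directed landscape.

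\subsection*{Main results and an overview of the proofs}

Let $\om=(\om_v)_{v\in\Z^2}$ be independent exponential weights of mean $1$. We label the site in column $x+k$ and row $k$ by $(x,k)$. For $j<k$, let $T(x,j;y,k)$ be the maximal weight of an up-right path that starts at $(x,j)$ and ends at the site directly below $(y,k)$. For $u=(x,a;y,b)$ in $\Rd=\{(x,a;y,b):a<b\}$, set
\begin{equation}\label{E:scaling}
\cL_n(u)=\frac{T(2^{5/3}n^{2/3}x,\,na;\;2^{5/3}n^{2/3}y,\,nb)-4n(b-a)-2^{8/3}n^{2/3}(y-x)}{2^{4/3}n^{1/3}}.
\end{equation}
Integer parts are suppressed throughout. The function $\cL_n$ converges in law to the directed landscape $\cL$. For fixed $u$, the landscape almost surely has a unique geodesic $\ga_u:[a,b]\to\R$.

Now let the weights move. Let $\zeta_v(\sigma)$ be independent stationary standard complex Ornstein--Uhlenbeck processes, with correlation $e^{-|\sigma|/2}$. For every $\sigma$ the weights $|\zeta_v(\sigma)|^2$ are independent exponentials. Write $\cL_n^s$ for \eqref{E:scaling} computed from these weights at time $\sigma=2^{2/3}n^{-1/3}s$.

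A \textbf{cylinder function} is a function $F=\phi(\cL(u_1),\dots,\cL(u_k))$, where $\phi$ and its first two derivatives are bounded. For a time interval $I$, define the \textbf{overlap form}
\begin{equation}\label{E:form}
\cE_I(F)=\E\sum_{i,j=1}^k\partial_i\phi\,\partial_j\phi\;\big|\{t\in I:\ga_{u_i}(t)=\ga_{u_j}(t)\}\big|,\qquad \cE=\cE_\R .
\end{equation}

\begin{theorem}\label{T:main}
The functions $(s,u)\mapsto\cL_n^s(u)$ converge in law, uniformly on compact subsets of $\R\times\Rd$, to a random continuous function $\cL^s(u)$, the \textbf{dynamical directed landscape}. It has the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item The process $s\mapsto\cL^s$ is a stationary reversible Markov process, and each $\cL^s$ is a directed landscape.
\item For every cylinder function, $\frac1{2s}\E(F(\cL^s)-F(\cL^0))^2\to\cE(F)$ as $s\downarrow0$.
\item For $q>0$, the function $q^{-1}\cL^{s/q}(q^2x,q^3a;q^2y,q^3b)$ has the same law as $\cL^s(x,a;y,b)$. The law is also preserved when a translation, shear or reflection symmetry of the landscape is applied to all the $\cL^s$ at once.
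\item As $s\to\infty$, the pair $(\cL^0,\cL^s)$ converges in law to two independent landscapes.
\end{enumerate}
\end{theorem}

The transition probabilities of the limit can be described without reference to any lattice model. Given a pair $(\cL,\cL')$ and an interval $I$, let $\cL^I$ be the function that agrees with $\cL'$ on the slab $\R\times I$ and with $\cL$ before and after it, the pieces being joined by metric composition.

\begin{theorem}\label{T:char}
Fix $s\ge0$. The law of $(\cL^0,\cL^s)$ is the only law of a pair $(\cL,\cL')$ of directed landscapes with the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item The pair is exchangeable, and its restrictions to nonoverlapping slabs are independent.
\item For every cylinder function, $\frac12\E(F(\cL)-F(\cL'))^2\le s\,\cE(F)$.
\item Let $F$ be a cylinder function, and take partitions $\{I_i\}$ of a compact interval containing its time coordinates. As the mesh tends to $0$,
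$\sum_i\frac12\E(F(\cL)-F(\cL^{I_i}))^2\to s\,\cE(F)$.
\end{enumerate}
\end{theorem}

The mixing in Theorem \ref{T:main} comes from a sharp noise sensitivity theorem. We prove this for independent resampling, which decorrelates more slowly than the Ornstein--Uhlenbeck dynamics.

\begin{theorem}\label{T:noise}
Replace each weight independently with probability $p_n$ by a fresh copy, and let $\cL_n'$ be \eqref{E:scaling} in the new environment. Fix $u\in\Rd$. The following are equivalent:
\begin{enumerate}[label=(\roman*),nosep]
\item $p_nn^{1/3}\to\infty$.
\item $\Corr(\cL_n(u),\cL_n'(u))\to0$.
\item $(\cL_n,\cL_n')$ converges in law to two independent directed landscapes.
\end{enumerate}
Moreover, $\Corr(\cL_n(u),\cL_n'(u))\to1$ if and only if $p_nn^{1/3}\to0$. In that case the expected number of sites at which the two geodesics for $u$ differ is $o(n)$.
\end{theorem}

\begin{remark}
For resampling we obtain the threshold but not the scaling limit. We expect the same limit after a linear change of time. Proving this requires a law of large numbers for the influences of sites along a geodesic, which we do not establish.
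\end{remark}

The proofs have three parts. The first is a separation estimate. Take a geodesic in the original environment and one in the perturbed environment. At a given row, they are very likely either to coincide or to be macroscopically far apart. This rules out any contribution to the limit from small scales.

The second part is an exchange argument. We replace one coupling of two landscapes by another, one thin slab at a time. Direct expansion would produce a singular drift term, created by the switching of geodesics. Reversibility removes this term. What remains is a nonnegative quadratic form, and Cauchy--Schwarz bounds it by quantities that involve only one perturbed slab.

For the third part, we bound the covariance of two last passage values by the probability that two geodesics pass through the same small box. This bound is exactly critical, because Brownian motion has survival exponent $3/4$ in a wedge of angle $2\pi/3$. The separation estimate converts the bound into an overlap. Since the overlap is the derivative of the covariance, it is integrable in $s$, and this gives the decay.

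\subsection*{Related work}

Chaos for directed polymers has a long history in physics, see \citet{SB}. \citet{Cha} expressed the variance of a Gaussian last passage value as a time integral of overlaps. This underlies the chaotic half of the theorem of \citet{GH}, and also our Section \ref{S:noise}. The use of near-maximizers to prove that geodesics are stable is due to \citet{GH}. \citet{ADS} studied the transition for general weights, and \citet{AHT} proved noise sensitivity for geometric last passage values by bounding influences. See also \citet{HP} on black noise and \citet{GGH} on temperature chaos. The spectral approach to noise sensitivity goes back to \citet{BKS}.

\citet{DZ} used a Lindeberg exchange of thin slabs to characterize the static landscape. Our version for reversible pairs is inspired by theirs. The idea of controlling a geodesic by two coupled stationary walks, one on each side, is from \citet{BBS1,BBS2}.

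\subsection*{Organization of the paper}

Section \ref{S:prelim} explains the time scale and lists the static results that we use. Section \ref{S:sep} proves the separation estimate. Section \ref{S:conv} proves Theorem \ref{T:char} and all of Theorem \ref{T:main} except mixing. Section \ref{S:noise} proves Theorem \ref{T:noise} and mixing.

\section{Dynamical last passage percolation and the directed landscape}\label{S:prelim}

A geodesic across $n$ rows collects weight about $4n$. After a short time $\sigma$, the weight of this same path has random fluctuations of variance about $8n\sigma$. These are comparable to the static fluctuations $n^{1/3}$ when $\sigma$ has order $n^{-1/3}$. The fluctuations of two paths are correlated through their common part, which leads to \eqref{E:form}.

We use two dynamics for a single weight: the Ornstein--Uhlenbeck dynamics above, and resampling at rate $1$. Let $R_\sigma$ be the resampling semigroup for the whole environment. Products of Laguerre polynomials diagonalize both dynamics. In time $\sigma$, a factor of degree $d\ge1$ is multiplied by $e^{-\sigma d}$ under the first and by $e^{-\sigma}$ under the second.

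Call $(\om,\om')$ a \textbf{$\sigma$-perturbation} if each $\om_v'$ is obtained from $\om_v$, independently, by running one of the dynamics for a time $\sigma_v\le\sigma$. For Lipschitz functions $f$, the inequality $1-e^{-x}\le x$ gives
\begin{equation}\label{E:stable}
\tfrac12\E(f(\om)-f(\om'))^2\le\sum_v\sigma_v\,\E[\om_v(\partial_vf)^2].
\end{equation}
In particular, $\E(T(p;q)-T'(p;q))^2\le2\sigma\,\E T(p;q)$.

For a lattice path $\ga$, let $\ga(k)$ be the position at which it enters row $k$. If $\ga$ is the geodesic from $p$ to $q$, then $\ga(k)$ maximizes $x\mapsto T(p;x,k)+T(x,k;q)$, and the maximum is $T(p;q)$. The constants $c,C>0$ may change from line to line. Besides the defining properties and symmetries of the landscape, we use the following known results.

\begin{description}
\item[(K1) Convergence] \citep{DV}. We have $\cL_n\Rightarrow\cL$ uniformly on compact sets. In a suitable coupling, rescaled geodesics with convergent endpoints are precompact in the uniform norm, and their limit points are geodesics of $\cL$. All moments of $\cL_n(u)$ are bounded in $n$ \citep{LR}.

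\item[(K2) Tails] \citep{LR,BSS,BGZ}. Let $1\le K\le R\le N^c$ and $N\le k\le2N$. With probability at least $1-CR^2e^{-K^c}$, for all $|x|,|y|\le RN^{2/3}$ we have
$$\Big|T(x,0;y,k)-4k-2(y-x)+\frac{(y-x)^2}{4k}\Big|\le KN^{1/3},$$
and the geodesic stays within $KN^{2/3}$ of the straight segment.

\item[(K3) Busemann increments] \citep{FS,BBS2,EJS}. Let $1\le K\le N^c$ and $N/2\le k-j\le N$. Put $\theta=C_0KN^{-1/3}$, for a suitable constant $C_0$. There are sequences $X^-\le X^+$, determined by the rows below $k$, with the joint law of the service times and the interdeparture times of a stationary M/M/1 queue. The service rate is $\frac12+\theta$, the arrival rate is $\frac12-\theta$, and customers are served from left to right. With probability at least $1-Ce^{-K^c}$,
$$X^-(y)\le T(x,j;y,k)-T(x,j;y-1,k)\le X^+(y)\qquad\text{for all }|x|,|y|\le5KN^{2/3}.$$
Rotating the lattice by $\pi$ gives sequences $\hat X^-\le\hat X^+$ that bound $T(y-1,k;x,l)-T(y,k;x,l)$ in the same way. They are determined by the rows from $k$ upward, and their queue runs from right to left.

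\item[(K4) Landscape geodesics.] For fixed $u$, the H\"older-$\frac12$ constant of $\ga_u$ exceeds $m$ with probability at most $Ce^{-m^c}$ \citep{DOV}. Almost surely, if $u_m\to u$ and the geodesic for $u$ is unique, then any geodesics for $u_m$ agree with it off a set of times whose measure tends to $0$ \citep{BGH,DSV}.

\item[(K5) Brownian regularity.] On a compact interval, the increments of $\cL(0,0;\cdot,1)$ have a bounded density with respect to Brownian motion of variance $2$ \citep{Dau}. If $h$ is continuous on a compact interval, the increments of $y\mapsto\max_x[h(x)+\cL(x,0;y,1)]$ are locally absolutely continuous with respect to this Brownian motion \citep{SV}.
\end{description}

\section{Separation of geodesics}\label{S:sep}

A \textbf{$K$-crossing of $(z,k,N)$} is a geodesic from $(x,k-N)$ to $(y,k+N)$ with $|x-z|,|y-z|\le KN^{2/3}$. Let $\cT$ be the set of positions $\ga(k)$ of all such crossings in the environment $\om$, and define $\cT'$ similarly for $\om'$. The law of $(\cT-z,\cT'-z)$ is unaffected by translating the environments, so we take $z=0$ in the statements.

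\begin{prop}\label{P:sep}
For all $K,s\ge1$ there is a constant $C$ such that for all $N$, all $\delta>0$ and every $sN^{-1/3}$-perturbation,
$$\p\big(0<|x-x'|\le\delta N^{2/3}\text{ for some }x\in\cT,\ x'\in\cT'\big)\le C\delta^c .$$
\end{prop}

We first locate the places where a crossing can occur. Take independent pairs $X^\pm$ and $\hat X^\pm$ as in (K3), and put $U=X^+-\hat X^-$ and $V=X^--\hat X^+$. The \textbf{data} of an interval $J=[y_0,y_1]$ are the four sequences restricted to $(y_0,y_1]$. Call $J$ \textbf{$H$-exposed} if
$$\sum_{y_0-m<y\le y_0}U(y)\ge-H\quad\text{and}\quad\sum_{y_1<y\le y_1+m}V(y)\le H\qquad\text{for all }m\le\theta^{-2}.$$

\begin{lemma}\label{L:exposed}
If $H\ge0$ is a function of the data of $J$, then given the data, $J$ is $H$-exposed with probability at most $C\theta^2(1+H)^2$. If $|J|\le\theta^{-2}$, then $U=V$ on $(y_0,y_1]$ with probability at least $1-C\theta|J|^{1/2}$.
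\end{lemma}

\begin{proof}
Let $w$ be the sojourn time of customer $y_0$. It is exponential with rate $2\theta$. By Burke's theorem, $w$ is independent of $(X^+(y))_{y\le y_0}$. Both are independent of the later interarrival and service times. Hence $X^+$ to the left of $J$, the pair $X^\pm$ on $J$, and $X^-$ to the right of $J$ are independent. In the same way, $\hat X^-$ to the left, $\hat X^\pm$ on $J$, and $\hat X^+$ to the right are independent.

Thus the two conditions for exposure concern two random walks that are independent of each other and of the data. Their steps are differences of exponentials with mean $O(\theta)$. By the ballot estimate, each condition has probability at most $C\theta(1+H)$.

Next, $X^+=X^-$ on $J$ unless the server idles there. Idling requires $w$ to be smaller than the maximum over $y\in(y_0,y_1]$ of the sum of the interarrival times in $(y_0,y]$ minus the service times in $(y_0,y)$. This maximum is independent of $w$ and has mean at most $C|J|^{1/2}$. The same argument applies to $\hat X^\pm$.
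\end{proof}

The next lemma treats a single distance $d$, when the perturbation is weak.

\begin{lemma}\label{L:one-scale}
Let $d\ge1$ be an integer, $\rho=dN^{-2/3}\le\frac12$ and $1\le K\le N^c$. For every $\rho^8N^{-1/3}$-perturbation,
$$\p\big(d\le|x-x'|\le2d\text{ for some }x\in\cT,\ x'\in\cT'\big)\le CK^4\rho^{1/4}+Ce^{-K^c}.$$
\end{lemma}

\begin{proof}
We may assume $4d\le\theta^{-2}$, since the bound is trivial otherwise. We work on the events in (K2) and (K3) for both environments. Then $\cT$ and $\cT'$ lie in $[-2KN^{2/3},2KN^{2/3}]$. Cover this interval by $O(K/\rho)$ intervals $J$ of length $4d$, so that any two points within distance $2d$ lie in a common $J$.

\textbf{Step 1: Bad intervals are avoided.} For a crossing from $p$ to $q$, the profile $Z(y)=T(p;y,k)+T(y,k;q)$ has increments between $V$ and $U$. If its maximum lies in $J$, then $J$ is $H$-exposed, where $H$ is the largest absolute sum of $U$ or $V$ over a subinterval of $J$. We have $\E(1+H)^4\le Cd^2$.

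Let $m=\max(1,\lfloor\rho^3d\rfloor)$, and let $\Lambda$ be a walk on $J$ with increments $V$. Call $J$ \emph{bad} if one of the following holds:
\begin{itemize}[nosep]
\item $U\ne V$ somewhere on $J$;
\item $\Lambda$ is within $6\rho\sqrt d$ of its maximum at two points at distance at least $d$;
\item $|\Lambda(y)-\Lambda(y')|>\rho\sqrt d$ for some $y,y'$ with $|y-y'|<m$.
\end{itemize}
The first event has probability at most $CK\sqrt\rho$ by Lemma \ref{L:exposed}. For the second, cut $J$ into at most $12$ blocks of length $\lceil d/3\rceil$. One block lies between the two points. The maxima of $\Lambda$ on its two sides differ by the increment across the block plus an independent variable. That increment has density at most $Cd^{-1/2}$, so the probability is at most $C\rho$. The third event is empty if $m=1$. Otherwise, Doob's inequality with eighth moments bounds its probability by $C(d/m)\,m^4/(\rho^8d^4)\le C\rho$.

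Badness depends only on the data of $J$. By Lemma \ref{L:exposed} and Cauchy--Schwarz, the probability that $\cT$ meets a bad interval is at most
$$C\frac K\rho\,\theta^2d\,(K\sqrt\rho)^{1/2}\le CK^4\rho^{1/4}.$$
The same holds for $\cT'$ and the intervals that are bad for $\om'$.

\textbf{Step 2: Comparing the environments.} Let $Z_0$ and $Z_0'$ be the profiles from $(0,k-N)$ to $(0,k+N)$ in the two environments. By \eqref{E:stable}, $\E(Z_0(y)-Z_0'(y))^2\le C\rho^8N^{2/3}=C\rho^7d$. Our intervals contain $O(K\rho^{-4})$ multiples of $m$. By Chebyshev's inequality, $|Z_0-Z_0'|\le\rho\sqrt d$ at all of them, except with probability $CK\rho$.

Assume that none of the exceptional events occurs, and let $x\in\cT$ and $x'\in\cT'$ lie in a common $J$. Then $J$ is bad for neither environment. All profiles in $\om$ have increments $V$ on $J$, so $x$ maximizes $Z_0$ on $J$. Likewise, $x'$ maximizes $Z_0'$ on $J$. By the third bullet, $|Z_0-Z_0'|\le3\rho\sqrt d$ throughout $J$. Therefore $Z_0(x')\ge Z_0(x)-6\rho\sqrt d$, and the second bullet gives $|x-x'|<d$.
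\end{proof}

A perturbation that is critical at scale $N$ is weak at a smaller scale $M$. We will apply Lemma \ref{L:one-scale} in a thin slab, at the few locations that the rest of the environment allows.

\begin{proof}[Proof of Proposition \ref{P:sep}]
We may assume that $\delta$ is small in terms of $K$ and $s$. Let $d$ be a power of $2$ with $r:=dN^{-2/3}\le\delta$. It suffices to bound the probability of a distance in $[d,2d]$ by $Cr^c$, and to sum over $d$. For a small absolute constant $\kappa$, put
$$\ep=r^{10/7},\qquad M=\ep N,\qquad\rho=dM^{-2/3}=r^{1/21},\qquad A=r^{-\kappa}\ge K.$$
Since $d\ge1$, we have $M\ge N^{1/21}$. Also, $sN^{-1/3}=s\rho^{10}M^{-1/3}\le\rho^8M^{-1/3}$.

\textbf{Step 1: A regularity event.} Apply (K3) at scale $N$ and level $A$, taking $X^\pm$ at row $k-M$ and $\hat X^\pm$ at row $k+M$. These sequences are independent of the thin slab formed by the rows in $[k-M,k+M)$. We require the following, in both environments:
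\begin{itemize}[nosep]
\item the events in (K2) and (K3) at scale $N$ and level $A$;
\item the event in (K2) for the thin slab, at scale $M$ with $K=R=A^2$, around every $z\in M^{2/3}\Z$ with $|z|\le5AN^{2/3}$;
\item $|\sum_{x<w\le y}(X(w)-2)|\le A^2(y-x+M^{2/3})^{1/2}$ for each of the four sequences $X$ and all $x<y$ in $[-5AN^{2/3},5AN^{2/3}]$.
\end{itemize}
In the last condition the drift contributes at most $CA^{3/2}(y-x)^{1/2}$. By a union bound over blocks of length $M^{2/3}$, the conditions fail with probability at most $Cr^{-C}e^{-A^c}$.

For a $K$-crossing $\ga$ from $p$ to $q$, put
\begin{gather*}
h(x)=T(p;x,k-M)-2x,\qquad g(y)=T(y,k+M;q)+2y,\\
S(x,y)=T(x,k-M;y,k+M)-2(y-x)-8M.
\end{gather*}
The pair $(x^*,y^*)=(\ga(k-M),\ga(k+M))$ maximizes $h(x)+S(x,y)+g(y)$. By (K3), the increments of $h$ and $g$ obey the bound in the third bullet.

\textbf{Step 2: Crossings are not steep.} Let $W=A^2M^{2/3}$. We claim that $|x^*-y^*|\le W$. If $w$ lies between $x$ and $y$, exchanging two crossing paths gives $S(x,y)+S(w,w)\le S(x,w)+S(w,y)$. If $|x^*-y^*|>W$, we split the distance into steps with lengths in $[W/2,W]$ and apply (K2) to each step. This gives
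$$S(x^*,y^*)\le-cA^4M^{1/3}|x^*-y^*|/W.$$
On the other hand, comparison with the pair $(x^*,x^*)$ gives
$$S(x^*,y^*)\ge S(x^*,x^*)-|g(y^*)-g(x^*)|\ge-3A^3M^{1/3}|x^*-y^*|/W.$$
As $A$ is large, the claim follows. By (K2), $\ga$ then stays within $CW$ of $x^*$ in the thin slab. The same holds for crossings in $\om'$.

\textbf{Step 3: Few locations are possible.} Let $z$ be the point of $M^{2/3}\Z$ closest to $x^*$. For $|w-z|\le\theta^{-2}$, comparison with the pair $(w,w)$ gives
$$(h+g)(w)\le h(x^*)+S(x^*,y^*)+g(y^*)-S(w,w)\le(h+g)(z)+H,$$
where $H=CA^3M^{1/3}$. The increments of $h+g$ lie between $V$ and $U$, so $\{z\}$ is $H$-exposed. By Lemma \ref{L:exposed}, this has probability at most $CA^8\ep^{2/3}$ for each of the $O(A\ep^{-2/3})$ possible values of $z$.

Suppose that a crossing $\ga'$ in $\om'$ has $d\le|\ga(k)-\ga'(k)|\le2d$. By Step 2, both paths restrict to $CA^2$-crossings of $(z,k,M)$. The existence of such a pair depends only on the thin slab, so it is independent of the exposure of $z$. By Lemma \ref{L:one-scale}, its probability is at most $CA^8\rho^{1/4}+Ce^{-A^c}$. The total probability is at most
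$$CA^{17}r^{1/84}+Cr^{-C}e^{-A^c},$$
which is at most $Cr^c$ when $\kappa$ is small.
\end{proof}

\begin{corollary}\label{C:equal}
Fix $u=(x,a;y,b)$ and $s$. Consider $sn^{-1/3}$-perturbations for which $\cL_n-\cL_n'\to0$ pointwise in probability. Let $\ga,\ga'$ be the two geodesics for $u$. Then $\p(\ga(k)\ne\ga'(k))\to0$, uniformly for $k/n$ in compact subsets of $(a,b)$. The same holds for the sites at which the two geodesics enter column $k$.
\end{corollary}

\begin{proof}
By (K1), both geodesics converge to the geodesic of the same landscape. Hence $|\ga(k)-\ga'(k)|=o(n^{2/3})$ in probability. Take $N$ to be a small multiple of $n$. For large $K$, both paths restrict to $K$-crossings of $(0,k,N)$ with probability close to $1$. Now apply Proposition \ref{P:sep}. For columns, reflect the lattice in the diagonal.
\end{proof}

\section{Uniform convergence}\label{S:conv}

\subsection{Uniqueness}

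Call a pair satisfying (a)--(c) of Theorem \ref{T:char} an \textbf{$s$-coupling}. We first show that there is at most one such law.

Fix $I=[a,b]$. A \textbf{boundary functional} of the slab is a random variable
$$Y=\max_{x,y}\,[h(x)+\cL(x,a;y,b)+g(y)].$$
Here $h$ and $g$ are deterministic, and each is either continuous or finite at only one point. We require that almost surely the bracket tends to $-\infty$ at infinity and the optimal path is unique. For $f=\phi(Y_1,\dots,Y_k)$, with $\phi$ as before, define $\cE(f)$ by \eqref{E:form} using the optimal paths.

\begin{lemma}\label{L:extend}
Property (b) extends to these functions $f$.
\end{lemma}

\begin{proof}
Replace the maximum defining $Y_j$ by $\lambda^{-1}\log\sum e^{\lambda[\,\cdots]}$, where the sum is over a finite grid of pairs $(x,y)$. This turns $f$ into a cylinder function. Let the grid become dense, and let $\lambda\to\infty$ sufficiently fast. The approximations converge to $Y_j$ almost surely. Their gradients are probability measures on the grid that concentrate at the optimal pair. By (K4), geodesics from nearby pairs overlap the optimal path for all but a vanishing amount of time. Both sides of (b) therefore converge, by bounded convergence.
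\end{proof}

\begin{prop}\label{P:unique}
Any two $s$-couplings have the same law.
\end{prop}

\begin{proof}
Let $Q$ and $\tilde Q$ be the two laws, and let $F,G$ be cylinder functions. Take a partition $I_1,\dots,I_m$ that has all their time coordinates among its points. Build a pair of landscapes from independent slabs, using $Q$ on $I_1,\dots,I_i$ and $\tilde Q$ on the others. Let $e_i=\E[F(\cL)G(\cL')]$ for this pair. By (a), it suffices to show that $e_m-e_0\to0$ with the mesh.

To compare $e_i$ with $e_{i-1}$, condition on both landscapes outside $I_i$. By metric composition, $F$ and $G$ almost surely become functions $f$ and $g$ of boundary functionals of the slab $I_i$. Exchangeability gives
$$\E_Q[f(\cL)g(\cL')]=\E[f(\cL)g(\cL)]-\tfrac12\E_Q\big[(f(\cL)-f(\cL'))(g(\cL)-g(\cL'))\big].$$
Consider the quadratic form $\mathcal R(f)=s\cE(f)-\frac12\E_Q(f(\cL)-f(\cL'))^2$, and define $\tilde{\mathcal R}$ from $\tilde Q$. Both are nonnegative by Lemma \ref{L:extend}. The form $\cE$ does not depend on the coupling. In terms of the associated bilinear forms, we get
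$$|e_i-e_{i-1}|=\big|\E[\mathcal R(f,g)-\tilde{\mathcal R}(f,g)]\big|\le\tfrac12\E\big[\mathcal R(f)+\mathcal R(g)+\tilde{\mathcal R}(f)+\tilde{\mathcal R}(g)\big].$$
The function $f$ depends only on the first landscape outside $I_i$, so
$$\E\mathcal R(f)=s\cE_{I_i}(F)-\tfrac12\E_Q(F(\cL)-F(\cL^{I_i}))^2.$$
The sum over $i$ tends to $0$ by (c). The other three terms are treated identically.
\end{proof}

\subsection{The exponential model}

Let $P_s^{n,I}$ be the semigroup that runs the Ornstein--Uhlenbeck dynamics for time $2^{2/3}n^{-1/3}s$ in the rows $nI$ only, and let $P^n_s=P_s^{n,\R}$. For a cylinder function $F$, write $F_n=F(\cL_n)$, and let $\ga_j$ be the lattice geodesic for $u_j$. Up to normalization, the gradient of $F_n$ in $\zeta_v$ is
$$D_vF_n=\frac{\zeta_v}{2\sqrt n}\sum_j\partial_j\phi\;\one(v\in\ga_j).$$
The normalization is such that the Dirichlet form of $P^{n,I}$ is $\cE_{n,I}(F)=\E\sum_{v\in nI}|D_vF_n|^2$, where the sum is over the sites in the rows $nI$.

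\begin{lemma}\label{L:energy}
Let $F$ be a cylinder function.
\begin{enumerate}[label=(\roman*),nosep]
\item For every interval $I$, we have $\cE_{n,I}(F)\to\cE_I(F)$.
\item Let $s$ range over a bounded set, and let $\{I_i\}$ be a partition of a fixed compact interval. As $s\max_i|I_i|\to0$,
$$\limsup_{n\to\infty}\sum_i\Big[\cE_{n,I_i}(F)-\frac1s\big\langle F_n,(1-P_s^{n,I_i})F_n\big\rangle\Big]\to0 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use the coupling in (K1), and fix a time $t$ interior to the domains of $\ga_{u_i}$ and $\ga_{u_j}$. By Proposition \ref{P:sep} with $\om'=\om$, the indicator of $\ga_i(nt)=\ga_j(nt)$ converges in probability to that of $\ga_{u_i}(t)=\ga_{u_j}(t)$. The common sites of two geodesics in one environment form a single path. By (K1), applied on a fine mesh of rows, the weight of a geodesic between rows $k$ and $l$ is $4(l-k)+o(n)$, uniformly in $k$ and $l$. Hence $\frac1{4n}\sum_{v\in\ga_i\cap\ga_j\cap nI}\om_v$ converges in probability to the overlap in \eqref{E:form}. The moment bounds give convergence of expectations.

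(ii) Each bracket is nonnegative by \eqref{E:stable}. For $r\le s$, let $\zeta^i$ be the environment obtained from $\zeta$ by running $P^{n,I_i}_r$. The gradient commutes with the Ornstein--Uhlenbeck semigroup up to a factor $e^{-\sigma/2}=1+o(1)$. Thus the $i$th bracket equals
$$\frac1{2s}\int_0^s\E\sum_{v\in nI_i}|D_vF_n(\zeta)-D_vF_n(\zeta^i)|^2\,dr+o_n(1).$$
Let $\ga_j^i$ be the geodesics for $\zeta^i$. By symmetry between the environments, the expectation is at most $C/n$ times
$$\sum_j\E\sum_{v\in\ga_j\cap nI_i}\Big[|\zeta_v-\zeta_v^i|^2+\om_v|\partial_j\phi(\zeta)-\partial_j\phi(\zeta^i)|^2+\om_v\one(v\notin\ga_j^i)\Big].$$
The maximum of $|\zeta_v-\zeta^i_v|^2$ over the $O(n^2)$ relevant sites has mean $O(n^{-1/3}\log n)$, so the first term is negligible. By \eqref{E:stable},
\begin{equation}\label{E:thin}
\E\big(\cL_n(u)(\zeta)-\cL_n(u)(\zeta^i)\big)^2\le2s|I_i|+o_n(1)\qquad\text{for every }u.
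\end{equation}
The weight of $\ga_j$ in the slab is at most $4n|I_i|+o(n)$. Hence the second term contributes at most $C\sum_is|I_i|^2$ in the limit.

For the third term, let $\Xi=\bigcup_i(\ga_j\setminus\ga_j^i)\cap nI_i$. Fix $\beta>0$. Suppose that $s\max|I_i|$ is small enough and $n$ is large. Then $\ga_j$ and $\ga_j^i$ enter any given row or column at the same site with probability at least $1-\beta$, provided it is at distance at least $\beta n$ from the ends. Indeed, otherwise a diagonal sequence would contradict Corollary \ref{C:equal}, because of \eqref{E:thin}.

At each site of $\Xi$, the path $\ga_j$ enters a new row or a new column, and $\ga_j^i$ enters that row or column elsewhere. In the slab $nI_i$, the path $\ga_j$ visits only columns within $o(n)$ of $nI_i$, with high probability. Hence $\E|\Xi|\le C\beta n$.

Finally, for small $\alpha$ there are at most $\binom{Cn}{\alpha n}^2$ subsets of size $\alpha n$ of up-right paths between the given endpoints. By Chernoff's bound, with high probability they all have weight at most $C\alpha\log(1/\alpha)\,n$. Taking $\alpha=\sqrt\beta$ shows that $n^{-1}\E\sum_{v\in\Xi}\om_v$ is small with $\beta$.
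\end{proof}

\begin{proof}[Proof of Theorem \ref{T:char}, and of Theorem \ref{T:main} except (iv)]
\textbf{Step 1: Two times.} Let $(\cL,\cL')$ be a subsequential limit of $(\cL_n^0,\cL_n^s)$. Property (a) is inherited from the lattice. Property (b) follows from \eqref{E:stable} and Lemma \ref{L:energy}(i). If only the rows $nI$ are perturbed, the resulting function converges jointly to $\cL^I$, since any limit is a landscape with the same restrictions to the three slabs. Hence (c) follows from Lemma \ref{L:energy}. By Proposition \ref{P:unique}, the whole sequence converges to the unique $s$-coupling. Let $P_s$ be the Markov operator of this coupling, and let $P_s^I$ be that of $(\cL,\cL^I)$.

\textbf{Step 2: $P_s^2=P_{2s}$.} By (a), the operator $P_s$ is self-adjoint and factorizes over slabs. So the coupling defined by $P_s^2$ satisfies (a). As $1-P_s^2\le2(1-P_s)$, it satisfies (b) with $2s$ in place of $s$. By Lemma \ref{L:extend}, its sums in (c) are at most $2s\cE(F)$. For the opposite bound, testing against cylinder functions gives
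$$\|P_s^IF\|^2\le\liminf_n\|P_s^{n,I}F_n\|^2=\lim_n\langle F_n,P_{2s}^{n,I}F_n\rangle=\langle F,P_{2s}^IF\rangle .$$
Thus its sums in (c) are at least those of $P_{2s}$. It is therefore a $2s$-coupling, and $P_s^2=P_{2s}$.

\textbf{Step 3: The Markov property.} Step 2 gives $\|P_s^nF_n\|\to\|P_sF\|$. Expanding the square, for every cylinder function $G$ we get
$$\|P_s^nF_n-G_n\|\to\|P_sF-G\|,$$
and $G$ can be chosen to make the right side arbitrarily small. For $s_0<\dots<s_k$ and cylinder functions $F^0,\dots,F^k$,
$$\E\prod_jF^j(\cL_n^{s_j})=\big\langle F_n^0,\;P^n_{s_1-s_0}\big(F_n^1\cdots P^n_{s_k-s_{k-1}}F_n^k\big)\big\rangle .$$
Apply the approximation successively, starting from the innermost factor. The right side converges to the same expression with $P$ in place of $P^n$. So the finite-dimensional distributions converge to those of a stationary reversible Markov process with transition operators $P_s$.

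\textbf{Step 4: Tightness.} Write $\zeta^s$ for the environment at rescaled time $s$. We have $\zeta^s=\zeta^0\cos\alpha+\xi\sin\alpha$, with $\xi$ an independent copy and $\alpha^2\le Csn^{-1/3}$. Differentiating along this rotation gives, for locally Lipschitz $f$,
$$\E|f(\zeta^s)-f(\zeta^0)|^4\le Cs^2\,\E\Big(\sum_v|D_vf|^2\Big)^2 .$$
Apply this to $f=\cL_n(u)$. Apply it also to the modulus $f=\sup|\cL_n(u)-\cL_n(u')|$, taken over $u,u'$ in a compact set with $|u-u'|\le\delta$. In both cases $\sum_v|D_vf|^2$ is at most $1/n$ times the largest passage time involved. So the expectation on the right is bounded uniformly in $n$ and $\delta$. By Kolmogorov's criterion, these processes are tight as continuous functions of $s$. At each fixed $s$, the modulus tends to $0$ in probability as $n\to\infty$ and then $\delta\to0$. It therefore does so uniformly on compact sets of $s$. This proves uniform convergence to a continuous limit.

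\textbf{Step 5: Properties (ii) and (iii).} Property (ii) is Lemma \ref{L:energy} with a single interval. Translations, shears and reflections preserve overlaps and map slabs to slabs, so they map $s$-couplings to $s$-couplings. The rescaling in (iii) multiplies squared values by $q^{-2}$ and overlaps by $q^{-3}$, so it maps an $(s/q)$-coupling to an $s$-coupling. Uniqueness and the Markov property give (iii).
\end{proof}

\section{The sharp threshold for noise sensitivity}\label{S:noise}

Fix $u=(x_0,a;y_0,b)$. Let $Y=\cL_n(u)$, and let $\ga$ be its geodesic. The main result of this section is the following.

\begin{prop}\label{P:decay}
We have $\lim_{s\to\infty}\limsup_{n\to\infty}\Var(R_{sn^{-1/3}}Y)=0$.
\end{prop}

Write $Y=\sum_\Sigma Y_\Sigma$ for the orthogonal Hoeffding decomposition over sets of sites, so that $R_\sigma Y_\Sigma=e^{-\sigma|\Sigma|}Y_\Sigma$. Let $\nu_n$ be the measure that puts mass $\|Y_\Sigma\|^2$ at $|\Sigma|n^{-1/3}$ for each $\Sigma\ne\emptyset$. Then
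$$\Var(R_{sn^{-1/3}}Y)=\int e^{-2sm}\,\nu_n(dm).$$
We must show that no subsequential limit of $\nu_n$ on $[0,\infty]$ has an atom at $0$. We need two lemmas. The first compares overlap with the derivative of this variance.

\begin{lemma}\label{L:overlap}
For $\sigma=sn^{-1/3}$,
$$\frac1n\sum_v\|R_\sigma\one(v\in\ga)\|^2\le C\int me^{-2sm}\,\nu_n(dm)+C\sigma .$$
\end{lemma}

\begin{proof}
Let $w$ be a standard exponential variable. For $0\le\tau\le\tau'$, the covariance of $(w-\tau)^+$ and $(w-\tau')^+$ is $e^{-\tau'}(2+\tau'-\tau)-e^{-\tau-\tau'}\ge\p(w>\tau')$. Taking mixtures shows that $\Var f(w)\ge\E f'(w)^2$ for convex increasing Lipschitz $f$. The function $R_\sigma Y$ has these properties in each weight, so
$$n^{1/3}\int me^{-2sm}\,\nu_n(dm)=\sum_v\E\Var\big(R_\sigma Y\mid(\om_{v'})_{v'\ne v}\big)\ge\sum_v\|\partial_vR_\sigma Y\|^2 .$$
Here $2^{4/3}n^{1/3}\partial_vR_\sigma Y$ is the probability, given $\om$, that $v$ lies on the new geodesic and was not resampled. The new environment is independent of the set of resampled sites. Hence dropping the second requirement changes the sum of the squared norms of these probabilities by at most $C\sigma n$.
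\end{proof}

\begin{lemma}\label{L:wedge}
Let $B_0,B_1,B_2$ be independent Brownian motions of variance $2$. For $A,L\ge1$,
$$\p\big(B_0(w)+B_i(w)\le A+w^{1/10}\text{ for all }w\le L,\ i=1,2\big)\le CA^2L^{-3/4}.$$
\end{lemma}

\begin{proof}
Let $Z_w\in\R^2$ have coordinates $A+w^{1/10}-B_0(w)-B_i(w)$, and let $\tau$ be its exit time from the positive quadrant. The coordinates have correlation $\frac12$. The linear map that makes them independent sends the quadrant to a wedge of angle $2\pi/3$. Let $\varphi$ be the pullback of the harmonic function $r^{3/2}\sin(3\alpha/2)$ on this wedge. Then $|\nabla\varphi(z)|\le C|z|^{1/2}$, and $\varphi\ge cL^{3/4}$ when both coordinates exceed $\sqrt L$.

Both coordinates of $Z_L$ exceed $\sqrt L$ with probability at least $c$. This event and $\{\tau>L\}$ are decreasing in the Brownian increments. By the Harris inequality,
\begin{equation}\label{E:harris}
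\p(\tau>L)\le CL^{-3/4}\,\E[\varphi(Z_L);\tau>L].
\end{equation}
For a constant barrier, the stopped process $\varphi(Z)$ is a martingale. Raising the barrier to the constant $A+w^{1/10}$ therefore gives the crude bound $\p(\tau>w)\le CA^{3/2}w^{-3/5}$ for $w\ge1$. H\"older's inequality with exponents $6$ and $6/5$ then gives $\E[|Z_w|^{1/2};\tau>w]\le CA^2(1+w)^{-1/4}$. By It\^o's formula,
$$\E[\varphi(Z_L);\tau>L]\le CA^{3/2}+CA^2\int_0^\infty w^{-9/10}(1+w)^{-1/4}\,dw\le CA^2 .$$
Now use \eqref{E:harris}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:decay}]
Pass to a subsequence along which $\nu_n\to\nu$. We choose parameters $\beta,A_0,\delta,\eta,\ep$ in this order, with $A_0$ a large power of $2$ and the others small. We always let $n\to\infty$ first. Put
$$s=\eta\ep^{-1/3},\qquad\sigma=sn^{-1/3}=\eta(\ep n)^{-1/3}.$$
Constants may depend on $u$ and $\beta$.

\textbf{Step 1: Reduction to boxes.} In the rescaled plane, let $\Omega=[-1/\beta,1/\beta]\times[a+\beta,b-\beta]$. The sets $\Sigma$ that meet a given region have total mass equal to half the mean square change in $Y$ when that region is resampled. For the part below $\Omega$ this is $o_\beta(1)$, since $\cL(x_0,a+\beta;y_0,b)\to\cL(u)$ in $L^2$ as $\beta\to0$. The part above is similar. The two sides also contribute $o_\beta(1)$, since the geodesic is unlikely to reach them. So we need only consider $\Sigma\subset\Omega$.

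Tile $\Omega$ by $O(\ep^{-5/3})$ boxes of width $\ep^{2/3}$ and height $\ep$, arranged in slabs. Each nonempty $\Sigma\subset\Omega$ meets some box $B$ and has no site in the rows below $B$. Fix $B$. Obtain $\om'$ from $\om$ by resampling all rows below $B$, and applying $R_\sigma$ in the other rows. Put $f(\om)=\E[Y(\om')\mid\om]$, and let $\tilde\om$ be $\om$ with the box $B$ resampled. Summing over the sets just described,
$$\sum_\Sigma e^{-2\sigma|\Sigma|}\|Y_\Sigma\|^2=\E\big[\big((f(\om)-f(\tilde\om))^+\big)^2\big].$$
Obtain $\om''$ from $\tilde\om$ with the same resampling randomness that produced $\om'$ from $\om$. Then $\om'$ and $\om''$ differ only in $B$. Put $\Delta_B=(Y(\om')-Y(\om''))^+$, and for a nonnegative variable $X$ write $\|X\|_B=\|\E[X\mid\om,\tilde\om]\|_2$. We have shown that
\begin{equation}\label{E:boxes}
\nu(\{0\})\le o_\beta(1)+\limsup_n\sum_B\|\Delta_B\|_B^2 .
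\end{equation}
Note that $\Delta_B=0$ unless the geodesic $\ga'$ of $\om'$ meets $B$.

\textbf{Step 2: The picture near a box.} Translate and rescale by the $1{:}2{:}3$ scaling so that $B$ becomes $[0,1]^2$. Let $S,S',S''$ be the passage values across the slab of $B$ in $\om,\om',\om''$. In $\om'$, let $h$ be the profile from $(x_0,a)$ to the bottom of the slab, and $g$ the profile from its top to $(y_0,b)$. The path $\ga'$ crosses the slab at the pair $(x^*,y^*)$ that maximizes $h(x)+S'(x,y)+g(y)$. The function $h$, the function $g$ and the triple of slab environments are independent. Also, $h$ is independent of $(\om,\tilde\om)$ and of the rest of $\om'$ and $\om''$.

Let $W_*$ be the largest power of $2$ not exceeding $\ep^{-2/3}$. By (K5), the limiting increments of $h$ and $g$ on $[-W_*,W_*]$ have density at most $C$ with respect to Brownian motion, uniformly in $\ep$ and $B$.

Call a power of two $W\le W_*$ \emph{regular} if for all $x,y\in[-W,W]$:
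\begin{itemize}[nosep]
\item $|h(x)-h(y)|$ and $|g(x)-g(y)|$ are less than $W^{1/20}(1+|x-y|)^{1/2}$;
\item $|S(x,y)+(x-y)^2|\le W^{1/20}$, the corresponding geodesic stays within $W^{1/20}$ of the straight segment, and the same holds for $S'$ and $S''$.
\end{itemize}
For Brownian $h$ and $g$, and by (K2), $W$ is irregular with probability at most $Ce^{-W^c}$. Fix a large power of two $W_0\le A_0$. Let $\mathbf A$ be the largest irregular $W\ge W_0$, or $W_0$ if there is none.

Consider the event that $\mathbf A>W_*/4$, or that $\ga'$ meets $B$ with $\max(|x^*|,|y^*|)>W_*$. By (K4) and (K5), its limiting probability is at most $C\exp(-\ep^{-c})$. Since $Y$ has bounded fourth moments, it contributes $o_\ep(1)$ to \eqref{E:boxes}. We discard it.

Suppose that $\ga'$ meets $B$ and $\mathbf A\le A$, where $A\le W_*/4$ is a power of $2$. If $W\ge2A$ and $x^*,y^*\in[-W,W]$, then comparison with $(x^*,x^*)$ gives $|x^*-y^*|\le CW^{1/20}$. Since $\ga'$ meets $B$, it follows that $|x^*|,|y^*|\le CW^{1/20}\le W/2$. Descending from $W_*$, we get $x^*,y^*\in[-A,A]$. Therefore
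\begin{equation}\label{E:Delta}
\Delta_B\le\ep^{1/3}\,|S'-S''|(x^*,y^*)\le C\ep^{1/3}A.
\end{equation}
Comparing $(x^*,y^*)$ with pairs on the diagonal shows also that the following event occurs:
$$\mathsf C_A=\big\{(h+g)(\pm(2A+w))-(h+g)(\pm2A)\le CA+w^{1/10}\text{ for all }0\le w\le W_*/2\big\}.$$

\textbf{Step 3: The wedge bound.} Let $\mathsf F$ be an event determined by the slab environments and the increments of $h,g$ on $[-2A,2A]$. Let $\tilde{\mathsf C}_A$ be the event $\mathsf C_A$ with $h$ replaced by an independent copy. Conditioning on everything except $h$ gives
$$\|\one(\mathsf C_A\cap\mathsf F)\|_B^2\le\p(\mathsf C_A\cap\tilde{\mathsf C}_A\cap\mathsf F).$$
Let $n\to\infty$, and replace the three profiles by independent Brownian motions at the price of a constant factor. Then $\mathsf F$, the conditions on the left and the conditions on the right are independent. Applying Lemma \ref{L:wedge} on each side, with $L=W_*/2$, gives
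\begin{equation}\label{E:key}
\limsup_n\|\one(\mathsf C_A\cap\mathsf F)\|_B^2\le CA^4\ep\;\bar\p(\mathsf F).
\end{equation}
We use this for unions of two kinds of events. If $\mathsf F$ depends only on the slabs, it is exactly independent of the profiles, and $\bar\p(\mathsf F)=\limsup_n\p(\mathsf F)$. If $\mathsf F$ is a condition that passes to the limit under (K1), then $\bar\p(\mathsf F)$ is the largest probability of the limiting condition over subsequential limits of the slabs, with $h$ and $g$ Brownian.

For $A>A_0$, take $\mathsf F=\{A\text{ is irregular}\}$. By \eqref{E:Delta}, \eqref{E:key} and the triangle inequality, the events $\{\mathbf A>A_0\}$ contribute to \eqref{E:boxes} at most
\begin{equation}\label{E:large}
C\ep^{-5/3}\Big(\sum_{A>A_0}\ep^{1/3}A\cdot A^2\ep^{1/2}e^{-A^c}\Big)^2=C\Big(\sum_{A>A_0}A^3e^{-A^c}\Big)^2 .
\end{equation}
The powers of $\ep$ cancel exactly. It remains to bound $CA_0^2\ep^{2/3}\sum_B\|\one(\mathsf M_B)\|_B^2$, where $\mathsf M_B$ is the event that $\ga'$ meets $B$, $\mathbf A\le A_0$, and the discarded event does not occur. By Step 2, $\mathsf M_B\subset\mathsf C_{A_0}$.

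\textbf{Step 4: From boxes to sites.} Let $\pi$ and $\pi'$ be the optimal paths across the slab in $\om$ and $\om'$, for the same boundary data $h,g$ restricted to $[-2A_0,2A_0]$. On $\mathsf M_B$, the path $\ga'$ follows $\pi'$. Let $\mathsf F_0$ be the event that $\pi$ and $\pi'$ are at uniform distance at least $\delta$, in the units of Step 2.

We claim that $\bar\p(\mathsf F_0)\to0$ as $\eta\to0$, uniformly in $\ep$ and $B$. The slab has $\ep n$ rows, so by \eqref{E:stable} corresponding rescaled passage values in $\om$ and $\om'$ differ by $O(\eta)$ in mean square. As $\eta\to0$, every limit of the pair of slabs thus consists of two identical landscapes. With Brownian boundary data, the optimal path in a landscape is almost surely unique. Indeed, at each rational time it maximizes a sum of two profiles that are independent given the data and locally absolutely continuous with respect to Brownian motion, by (K5). The claim follows from (K1).

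Fix a row $j$ in the middle third of the slab, and let $z$ be the lattice position of the left side of $B$. On $\mathsf M_B$, both $\pi$ and $\pi'$ restrict to $CA_0$-crossings of $(z,j,\ep n/3)$. Let $\cT_{B,j}$ be the set of positions at row $j$ of such crossings in $\om$ that lie in $[-3A_0,3A_0]$. Let $\mathsf F_j$ be the event that a crossing in $\om$ and a crossing in $\om$ or $\om'$ have distinct positions at row $j$ within distance $\delta$. By Proposition \ref{P:sep}, $\p(\mathsf F_j)\le C_{A_0}\delta^c$.

On $\mathsf M_B\setminus(\mathsf F_0\cup\mathsf F_j)$ we have
$$\ga'(j)=\pi'(j)=\pi(j)\in\cT_{B,j}\qquad\text{and}\qquad|\cT_{B,j}|\le CA_0/\delta .$$
The set $\cT_{B,j}$ is a function of $\om$. Put $q_{x,j}=\p(\ga'(j)=x\mid\om)$. By \eqref{E:key} and Cauchy--Schwarz,
$$\|\one(\mathsf M_B)\|_B^2\le CA_0^4\ep\,\big(C_{A_0}\delta^c+o_\eta(1)\big)+\frac{CA_0}{\delta}\,\E\sum_{x\in\cT_{B,j}}q_{x,j}^2+o_n(1).$$
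The variable $q_{x,j}$ is the same for all boxes in one slab, and each $x$ lies in $O(A_0)$ of the sets $\cT_{B,j}$. By Jensen's inequality, $\|q_{x,j}\|\le\|R_\sigma\one((x,j)\in\ga)\|$. Average over the $\ep n/3$ rows $j$, sum over $B$, and use Lemma \ref{L:overlap} together with $\ep^{-1/3}=s/\eta$. This gives
$$\limsup_nA_0^2\ep^{2/3}\sum_B\|\one(\mathsf M_B)\|_B^2\le CA_0^6\big(C_{A_0}\delta^c+o_\eta(1)\big)+\frac{CA_0^4}{\delta\eta}\int sme^{-2sm}\,\nu(dm).$$
As $\ep\to0$ we have $s\to\infty$, and the integral tends to $0$ by bounded convergence. Combine this with \eqref{E:boxes} and \eqref{E:large}. Then let $\eta\to0$, $\delta\to0$, $A_0\to\infty$ and $\beta\to0$, in that order. We conclude that $\nu(\{0\})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:noise} and Theorem \ref{T:main}(iv)]
We first extend Proposition \ref{P:decay} to a cylinder function $F$, by an argument of \citet{New}. For a large constant $C$, put $G=C\sum_j\cL_n(u_j)$. Then $G\pm F_n$ are increasing in the weights, and so are $R_\sigma(G\pm F_n)$. By the Harris inequality their covariance is nonnegative, which says that $\Var(R_\sigma F_n)\le\Var(R_\sigma G)$. Hence
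\begin{equation}\label{E:all}
\lim_{s\to\infty}\limsup_{n\to\infty}\Var(R_{sn^{-1/3}}F_n)=0 .
\end{equation}
Comparing eigenvalues as in Section \ref{S:prelim} gives $\Var(P_s^nF_n)\le\Var(R_{sn^{-1/3}}F_n)$. Therefore $\Var(P_sF)\to0$ as $s\to\infty$, which is Theorem \ref{T:main}(iv).

For Theorem \ref{T:noise}, write $1-p_n=\exp(-s_nn^{-1/3})$. Then $s_n$ tends to $0$ or to $\infty$ exactly when $p_nn^{1/3}$ does. By \eqref{E:all}, (i) implies (iii). By the moment bounds, (iii) implies (ii). Next,
$$\Corr(\cL_n(u),\cL_n'(u))=\frac{1}{\Var Y}\int e^{-s_nm}\,\nu_n(dm).$$
The variance of $Y$ has a positive limit, and $\int m\,\nu_n(dm)\le C$ by \eqref{E:stable}. By Jensen's inequality, the correlation is at least $e^{-Cs_n}$. So (ii) implies (i), and the correlation tends to $1$ if $s_n\to0$.

Conversely, suppose that the correlation tends to $1$ while $s_n$ stays bounded below along a subsequence. Along this subsequence $\nu_n$ concentrates at $0$, which contradicts Proposition \ref{P:decay}. Finally, if $s_n\to0$, then Corollary \ref{C:equal} applies by \eqref{E:stable}. Summing over rows and columns shows that the two geodesics differ at $o(n)$ sites in expectation.
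\end{proof}

\end{document}
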